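\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lmm}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fgg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sth}{\mathrel{:}}

\begin{document}

\title{Approximate Algebraic Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

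\begin{abstract}
We prove the polynomial Freiman--Ruzsa and Bogolyubov statements for subvarieties of arbitrary algebraic groups in characteristic zero: if $X$ is irreducible and $\dim X^{-1}X\le\dim X+k$, then $XX^{-1}XX^{-1}$ contains an algebraic subgroup $H$ with $\dim H\ge\dim X-Ck$ and $\dim HX\le\dim X+Ck$, where $C$ is an absolute constant.
\end{abstract}

\maketitle

\section*{Introduction}
Sanders \cite{S10} and Croot and Sisask \cite{CS10} showed that the fourth power of a finite $K$-approximate subgroup $A$ contains $S^8$ for some symmetric set $S$ of size comparable to $|A|$. This lemma, whose model theoretic counterparts are the stabiliser theorems of \cite{H12} and \cite{MW15}, underlies the structure theory of approximate groups \cite{BGT12}. It is a well-known problem whether one can take $|S|\ge K^{-O(1)}|A|$; see \cite[Problem 29]{G}. In $\FF_2^n$, the polynomial Bogolyubov conjecture even predicts a subgroup of that size inside a bounded sumset of $A$. The weaker polynomial Freiman--Ruzsa conjecture, which only asks to cover $A$ by $K^{O(1)}$ cosets of a subgroup no larger than $A$, was proved by Gowers, Green, Manners and Tao \cite{GGMT25}.

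For Bogolyubov's problem, the recent bounds of \cite{HKL26} and \cite{PRS26} are still quasi-polynomial, and \cite{HKL26} shows that almost periodicity in total variation cannot give polynomial ones. The proof in \cite{GGMT25} depends on commutativity. For general groups, quasi-polynomial structure theorems have lately been announced \cite{C26} (see also \cite{Q26}). For linear groups there are polynomial bounds \cite{BGT11,PS16}, but their exponents grow with the size of the matrices.

Both problems have a geometric form, in which $A$ becomes an irreducible subvariety $X$ of an algebraic group $G$, $\log|A|$ becomes $\dim X$, and $\log K$ becomes $k=\dim X^{-1}X-\dim X$. When $k=0$, it is classical that $X$ is dense in a coset. A polynomial bound now means an error which is linear in $k$ and independent of $G$. For commutative $G$ this is also classical in substance, since a general tangent hyperplane of a sum of two varieties touches it along a large coset; compare \cite{Z93} and \cite{D95}. For other groups these contact loci need not be cosets, and we know of no published linear bound.

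Here we solve the geometric problems for all algebraic groups in characteristic zero. As in \cite{GGMT25}, we repeatedly pass to a nearby object with smaller doubling. Each round has two steps. We first run Sanders' iteration on a function which measures how far the adjoint action moves subspaces of the Lie algebra, and obtain an almost invariant subspace. We then use this subspace to cut down a contact locus, and symplectic geometry shows that the result is much closer to a coset than $X$ was.\medskip

We prove:

\begin{theorem}\label{t:main} There is an absolute constant $C$ with the following property. Let $G$ be an algebraic group over an algebraically closed field of characteristic zero, and let $X\subseteq G$ be irreducible and locally closed, with $\dim X^{-1}X\le\dim X+k$. Then there is a connected algebraic subgroup $H\subseteq XX^{-1}XX^{-1}$ such that
\[\dim H\ge\dim X-Ck\qquad\text{and}\qquad\dim HX\le\dim X+Ck.\]
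\end{theorem}

In particular, $X$ is covered by a family of right cosets of $H$ of dimension at most $2Ck$. Counting points gives a statement about finite sets, whose exponent depends neither on the size of the matrices nor on the complexity of the set:

\begin{cor}\label{c:finite} There is an absolute constant $C$ such that for every integer $M\ge1$ there is $c>0$ with the following property. Let $\FF$ be a finite field of characteristic greater than $1/c$, let $n\le M$, and let $A\subseteq\GL_n(\FF)$ be a non-empty set defined, with parameters, by a ring formula of length at most $M$. Let $B\subseteq A$ be any subset with $|B|\ge|A|/M$ and $|B^{-1}B|\le K|B|$. Then there are a subgroup $\Gamma\le\GL_n(\FF)$ and a symmetric set $S\subseteq\Gamma$ such that
\begin{enumerate}
\item $|\Gamma|\le c^{-1}K^C|B|$, and at most $c^{-1}K^C$ right cosets of $\Gamma$ cover $B$,
\item $|S|\ge c|\Gamma|$ and $S^M\subseteq(BB^{-1})^8$, and
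\item if $B=A$, then $S$ is a subgroup.
\end{enumerate}
\end{cor}

We do not settle the problems for arbitrary finite sets, nor for varieties in small characteristic: the proof uses tangent spaces and generic smoothness throughout.\medskip

\textbf{Notations:} The ground field $\KK$ has characteristic zero and is pseudo algebraically closed, i.e.\ rational points are dense in every geometrically irreducible $\KK$-variety. Algebraically closed and pseudofinite fields are examples; the latter are needed only in Section \ref{s:finite}. Points have coordinates in the algebraic closure, and a point or subspace is \emph{rational} if it is defined over $\KK$. From now on a \emph{variety} is non-empty, smooth, geometrically irreducible and defined over $\KK$. Subvarieties are locally closed, and morphisms and algebraic subgroups are defined over $\KK$. The dimension of a set is that of its Zariski closure.

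We fix an algebraic group $G$ over $\KK$, not necessarily affine or connected, with Lie algebra $\fgg$. For $g\in G$ and a subspace $\fv\subseteq\fgg$ we write $g\fv\coloneqq\Ad_g\fv$. The tangent bundle of $G$ is trivialised by right translations. Thus, for a subvariety $X\subseteq G$, the tangent space $T_xX$ is a subspace of $\fgg$, and
\[T_{xg}(Xg)=T_xX,\qquad T_{gx}(gX)=gT_xX,\qquad T_{x^{-1}}(X^{-1})=x^{-1}T_xX.\]

\section{Tangent Spaces}
Let $f$ be a morphism defined on a variety $V$. By generic smoothness, there is a dense open subvariety $U\subseteq V$ such that $f(U)$ is a variety and $f\colon U\to f(U)$ is smooth. We choose one such $U$ for each $f$.

\begin{definition} A \emph{general fibre} of $f$ is the connected component, through a rational point of $U$, of a fibre of $f|_U$. When $f\colon X\times Y\to G$ is the multiplication map of two subvarieties of $G$, we put $X*Y\coloneqq f(U)$.\end{definition}

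A general fibre is a variety of dimension $\dim V-\dim f(V)$, and its tangent spaces are the kernels of $df$. The values of $f$ on general fibres are rational and dense in $f(V)$. The variety $X*Y$ is dense in $XY$, and for $(x,y)\in U$ we have Terracini's formula
\begin{equation}\label{e:terracini}T_{xy}(X*Y)=T_xX+xT_yY.\end{equation}

\begin{definition} For subspaces $\fu,\fv\subseteq\fgg$, the \emph{excess} of $\fu$ over $\fv$ is
\[e(\fu,\fv)\coloneqq\dim\fu-\dim(\fu\cap\fv)=\dim(\fu+\fv)-\dim\fv.\]
For subvarieties $X,Y\subseteq G$, we put
\[e(X,Y)\coloneqq\dim Y^{-1}X-\dim Y\qquad\text{and}\qquad d(X,Y)\coloneqq e(X,Y)+e(Y,X).\]\end{definition}

The excess of subspaces is increasing and subadditive in its first argument, and satisfies $e(\fu,\fw)\le e(\fu,\fv)+e(\fv,\fw)$. Moreover $e(\fu,\fv)-e(\fv,\fu)=\dim\fu-\dim\fv$, and the same identity holds for varieties. If $\fu$ moves in an algebraic family of subspaces of constant dimension, parametrised by a variety, then $e(\fu,\fv)$ is lower semicontinuous, so it takes its maximum on a dense open set.

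\begin{lmm}\label{l:distance} For subvarieties $X,Y\subseteq G$, we have
\[e(X,Y)=\max\{e(T_xX,T_yY)\sth x\in X,\ y\in Y\}.\]
In particular, $e$ and $d$ satisfy the triangle inequality.\end{lmm}
\begin{proof} The differential of $(y,x)\mapsto y^{-1}x$ has image $y^{-1}(T_yY+T_xX)$. In characteristic zero, its maximal rank is $\dim Y^{-1}X$.\end{proof}

\begin{lmm}\label{l:coset} If $e(X,X)=0$, then $H\coloneqq X^{-1}X$ is a connected algebraic subgroup, and $X$ is open in $xH$ for each $x\in X$.\end{lmm}
\begin{proof} Let $\bar H$ be the closure of $X^{-1}X$. It is irreducible of dimension $\dim X$, so $U\coloneqq x^{-1}X$ is dense and open in it. As $U^{-1}U=X^{-1}X$, we get $\bar H^{-1}\bar H\subseteq\bar H$, so $\bar H$ is a subgroup. Any two right translates of $U$ in $\bar H$ meet, whence $\bar H=U^{-1}U=H$.\end{proof}

The tangent spaces of a variety with small doubling are pairwise close, but they may span a very large space. We avoid this by passing to a subvariety.

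\begin{lmm}\label{l:trap} Suppose $e(X,X)\le k$, and put $m\coloneqq\dim X+k$. There are a variety $Y_0\subseteq X$ and rational subspaces $\fa,\fc\subseteq\fgg$ such that $T_yY_0\subseteq\fc\cap y\fa$ for all $y\in Y_0$, and
\[m-4k\le\dim Y_0\le\dim Y_0Y_0^{-1}\le\dim\fc\le\dim\fa\le m.\]\end{lmm}
\begin{proof} Take a general fibre of the multiplication $X^{-1}\times X\to G$, lying over $z$. It has the form $\{(x^{-1},xz)\sth x\in X_1\}$ for a variety $X_1\subseteq X$. Put $\fa\coloneqq T_z(X^{-1}*X)$. Then $\dim\fa\le m$ and $\dim X_1=2\dim X-\dim\fa\ge m-2k$. By \eqref{e:terracini}, $x^{-1}T_xX_1\subseteq\fa$ for all $x\in X_1$. Thus every tangent space of $X_1^{-1}$ lies in $\fa$, and Lemma \ref{l:distance} gives $\dim X_1X_1^{-1}\le\dim\fa$.

Next take a general fibre of $X_1\times X_1^{-1}\to G$, lying over $z'$. Let $Y_0\subseteq X_1$ be its first projection, and put $\fc\coloneqq T_{z'}(X_1*X_1^{-1})$. Then $\dim\fc=\dim X_1X_1^{-1}$ and $\dim Y_0=2\dim X_1-\dim\fc\ge m-4k$. Again by \eqref{e:terracini}, $T_yY_0\subseteq\fc$ for all $y\in Y_0$.\end{proof}

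\section{Almost Invariant Subspaces}
The iteration in the next proof is that of Sanders \cite{S10}. We apply it to the minimum of a submodular function on subspaces, in place of the size of a product set. Comparing two minimisers through their sum and intersection is familiar from Hamidoune's isoperimetric method \cite{Ha96}.

\begin{proposition}\label{p:invariant} For every $0<\varepsilon\le1/4$ there is $C_\varepsilon$ with the following property. Suppose $e(X,X)\le k$ for a real number $k>0$, and put $m\coloneqq\dim X+k$. Then there are a variety $Y\subseteq X$ and a rational subspace $\fv\subseteq\fgg$ such that, with $Z\coloneqq Y*Y^{-1}$,
\begin{enumerate}
\item $\dim Y\ge m-C_\varepsilon k$, $\dim Z\le m$ and $\dim\fv\le m+C_\varepsilon k$;
\item $e(z\fv,\fv)\le\varepsilon k$ and $e(T_zZ,\fv)\le49\varepsilon k$ for all $z\in Z$.
\end{enumerate}\end{proposition}
\begin{proof} Fix a strictly concave differentiable function $\varphi\colon\mathbb R\to\mathbb R$ with $\varphi(0)=0$ and $\varepsilon\le\varphi'\le2\varepsilon$. By compactness and concavity, there is $\eta>0$, depending only on $\varepsilon$, such that
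\begin{equation}\label{e:concave}2\varphi(s)-\varphi(s+j)-\varphi(s-j)>2\eta\qquad\text{whenever }|s|\le4/\varepsilon\text{ and }j\ge\varepsilon.\end{equation}
Take $Y_0$, $\fa$ and $\fc$ from Lemma \ref{l:trap}. For $y\in Y_0$, both $e(y\fa,\fc)$ and $e(\fc,y\fa)$ are at most $4k$.

For a variety $W\subseteq G$ and a rational subspace $\fv$, put $s(\fv)\coloneqq(\dim\fv-\dim\fa)/k$ and
\[E_W(\fv)\coloneqq\max_{w\in W}e(w\fa,\fv),\qquad\Phi_W(\fv)\coloneqq E_W(\fv)+k\varphi(s(\fv)),\qquad\mu(W)\coloneqq\min_{\fv}\Phi_W(\fv).\]
The function $\Phi_W$ increases with $W$, and $\Phi_{gW}(g\fv)=\Phi_W(\fv)$ for rational $g$. For each $w$, the function $\fv\mapsto e(w\fa,\fv)$ is submodular. As $W$ is irreducible, the maxima defining $E_W$ at finitely many subspaces are attained at a common $w$. Hence
\begin{equation}\label{e:submodular}E_W(\fv+\fv')+E_W(\fv\cap\fv')\le E_W(\fv)+E_W(\fv').\end{equation}

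Since $E_W(\fv)\ge\max\{0,-ks(\fv)\}$ and $2\varepsilon\le1/2$, we have
\[\Phi_W(\fv)\ge\max\{E_W(\fv)/2,\ \varepsilon ks(\fv)\}\ge0.\]
If $W\subseteq Y_0$, then $\Phi_W(\fc)\le4k$, because $s(\fc)\le0$. In that case $0\le\mu(W)\le4k$, and each minimiser $\fv$ of $\Phi_W$ satisfies
\begin{equation}\label{e:minimiser}E_W(\fv)\le8k\qquad\text{and}\qquad|s(\fv)|\le4/\varepsilon.\end{equation}
\smallskip

We define varieties $Y_0\supseteq Y_1\supseteq\cdots$ recursively. If there is a variety $W\subseteq Y_i$ with
\[\dim W\ge2\dim Y_i-m\qquad\text{and}\qquad\mu(W)<\mu(Y_i)-\eta k,\]
we put $Y_{i+1}\coloneqq W$; otherwise we stop. There are at most $4/\eta$ steps, and each of them at most doubles $m-\dim Y_i$. Let $Y$ be the last variety, and let $\fv$ minimise $\Phi_Y$. By \eqref{e:minimiser} and Lemma \ref{l:trap}, (1) holds with $C_\varepsilon\coloneqq\max\{4\cdot2^{4/\eta},4/\varepsilon\}$.\smallskip

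Consider a general fibre of $Y\times Y^{-1}\to G$, lying over $g$. Its first projection is a variety $W\subseteq Y\cap gY$ of dimension at least $2\dim Y-m$. Therefore $\mu(W)\ge\mu(Y)-\eta k$, whereas
\[\Phi_W(\fv)\le\Phi_Y(\fv)=\mu(Y)\qquad\text{and}\qquad\Phi_W(g\fv)\le\Phi_{gY}(g\fv)=\mu(Y).\]
Put $s\coloneqq s(\fv)$ and $j\coloneqq e(g\fv,\fv)/k$, so that $s(\fv+g\fv)=s+j$ and $s(\fv\cap g\fv)=s-j$. By \eqref{e:submodular},
\[\begin{aligned}2\mu(Y)-2\eta k&\le\Phi_W(\fv+g\fv)+\Phi_W(\fv\cap g\fv)\\
&\le2\mu(Y)-k\big(2\varphi(s)-\varphi(s+j)-\varphi(s-j)\big).\end{aligned}\]
Now \eqref{e:concave} forces $j<\varepsilon$. These points $g$ are dense in $Z$, so $e(z\fv,\fv)\le\varepsilon k$ for every $z\in Z$.\smallskip

It remains to bound the excess of the tangent spaces. By \eqref{e:minimiser} and the triangle inequality, $e(\fc,\fv)\le12k$. Hence $\Phi_Y(\fv)\le\Phi_Y(\fv+\fc)$ gives
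\[E_Y(\fv)-E_Y(\fv+\fc)\le2\varepsilon\,e(\fc,\fv)\le24\varepsilon k.\]
For $y$ in a dense open subset of $Y$, the left-hand side equals
\[\dim(y\fa\cap(\fv+\fc))-\dim(y\fa\cap\fv)=e(y\fa\cap(\fv+\fc),\fv)\ge e(T_yY,\fv),\]
since $T_yY\subseteq y\fa\cap\fc$. By semicontinuity, $e(T_yY,\fv)\le24\varepsilon k$ for all $y\in Y$. Finally, by \eqref{e:terracini}, each $z\in Z$ can be written as $z=y_1y_2^{-1}$ with $T_zZ=T_{y_1}Y+zT_{y_2}Y$. Thus
\[e(T_zZ,\fv)\le e(T_{y_1}Y,\fv)+e(zT_{y_2}Y,z\fv)+e(z\fv,\fv)\le49\varepsilon k.\qedhere\]\end{proof}

\section{Conormal Varieties}
The arguments in this section extend the usual proof of biduality for projective varieties. For the symplectic background, see \cite[Chapter 1]{CG97}.

\begin{definition} The \emph{conormal variety} of a subvariety $Z\subseteq G$ is
\[\Lambda(Z)\coloneqq\{(z,\xi)\in Z\times\fgg^*\sth\xi(T_zZ)=0\}.\]
For $p\in\Lambda(Z)$, we view $T_p\Lambda(Z)$ as a subspace of $\fgg\oplus\fgg^*$. We write $R_p$ for its projection to $\fgg^*$, and put $\fk_p\coloneqq\{u\in\fgg\sth(u,0)\in T_p\Lambda(Z)\}$.\end{definition}

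The conormal variety is a vector bundle over $Z$, of total dimension $\dim G$. Clearly $\fk_p\subseteq T_zZ$ for $p=(z,\xi)$.

\begin{lmm}\label{l:lagrangian} Let $p=(z,\xi)\in\Lambda(Z)$.
\begin{enumerate}
\item We have $\xi([\fk_p,\fk_p])=0$.
\item Let $u\in\fgg$ satisfy $\xi([u,T_zZ])=0$. Then $u\in\fk_p$ if and only if $R_p$ annihilates $u$.
\end{enumerate}\end{lmm}
\begin{proof} Let $\theta$ be the $1$-form on $G\times\fgg^*$ whose value at $(g,\xi)$ on a tangent vector $(u,\alpha)$ is $\xi(u)$. By the Maurer--Cartan equation,
\[d\theta\big((u,\alpha),(w,\beta)\big)=\alpha(w)-\beta(u)+\xi([u,w]),\]
which is a non-degenerate form on $\fgg\oplus\fgg^*$. As $\theta$ restricts to zero on $\Lambda(Z)$, so does $d\theta$, and (1) follows. Having dimension $\dim G$, the space $T_p\Lambda(Z)$ is then its own orthogonal. So $u\in\fk_p$ if and only if $\beta(u)=\xi([u,w])$ for all $(w,\beta)\in T_p\Lambda(Z)$. Since each such $w$ lies in $T_zZ$, this gives (2).\end{proof}

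\begin{lmm}\label{l:contact} Let $Z=X_1*X_2$ and $\delta\coloneqq\dim X_1+\dim X_2-\dim Z$. Then $\dim\fk_p\ge\delta$ for every $p\in\Lambda(Z)$.\end{lmm}
\begin{proof} Let $U\subseteq X_1\times X_2$ be the open set defining $Z$, and put
\[N\coloneqq\{(x,y,\xi)\sth(x,y)\in U,\ (xy,\xi)\in\Lambda(Z)\}.\]
This is a vector bundle over $U$, of total dimension $\dim G+\delta$. By \eqref{e:terracini}, $T_xX_1\subseteq T_{xy}Z$, so $(x,y,\xi)\mapsto(x,\xi)$ maps $N$ to $\Lambda(X_1)$. Every component of every fibre of this map has dimension at least $\delta$. Write $p=(xy,\xi)$ with $(x,y,\xi)\in N$. The fibre through this point embeds in $\Lambda(Z)\cap(Z\times\{\xi\})$ by $(x,y',\xi)\mapsto(xy',\xi)$. The tangent space of its image at $p$ lies in $\fk_p\times\{0\}$.\end{proof}

\begin{proposition}\label{p:rough} Let $Z$ and $\delta$ be as in Lemma \ref{l:contact}. Let $\fv$ be a rational subspace such that $e(z\fv,\fv)\le J$ and $e(T_zZ,\fv)\le J$ for all $z\in Z$. Then every general fibre of
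\[\pi\colon\Lambda(Z)\to\fgg^*\times\fv^*,\qquad(z,\xi)\mapsto\big(\xi,\ (\xi\circ\Ad_z)|_{\fv}\big),\]
has the form $V\times\{\xi\}$ for a variety $V\subseteq Z$ with
\[\dim V\ge2\delta-\dim\fv-2J\qquad\text{and}\qquad e(V,V)\le4J.\]\end{proposition}
\begin{proof} Let $V\times\{\xi\}$ be a general fibre, $z\in V$ and $p\coloneqq(z,\xi)$. Computing the kernel of $d\pi$, we find
\begin{equation}\label{e:tangent}T_zV=\{u\in\fk_p\sth\xi([u,z\fv])=0\}.\end{equation}
For $u\in\fk_p$, the functional $\xi([u,\cdot\,])$ vanishes on $\fk_p$, by Lemma \ref{l:lagrangian}(1). So the codimension of $T_zV$ in $\fk_p$ is at most
\[e(z\fv,\fk_p)=\dim\fv-\dim\fk_p+e(\fk_p,z\fv)\le\dim\fv-\dim\fk_p+2J,\]
where we used $\fk_p\subseteq T_zZ$ and $e(\fv,z\fv)=e(z\fv,\fv)$. Lemma \ref{l:contact} now gives the bound on $\dim V$.

Let $z'\in V$ be a second point, and put $p'\coloneqq(z',\xi)$. At both $p$ and $p'$, the image of $d\pi$ is the tangent space of the image of $\pi$ at $\pi(p)=\pi(p')$. Projecting to $\fgg^*$, we get $R_p=R_{p'}$. Put
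\[\fw\coloneqq z\fv+T_zZ+T_{z'}Z\qquad\text{and}\qquad\fu\coloneqq\{u\in T_{z'}V\sth\xi([u,\fw])=0\}.\]
By \eqref{e:tangent} at $z'$, the codimension of $\fu$ in $T_{z'}V$ is at most
\[e(\fw,z'\fv)\le e(\fw,\fv)+e(\fv,z'\fv)\le4J.\]
Take $u\in\fu$. As $u\in\fk_{p'}$, Lemma \ref{l:lagrangian}(2) at $p'$ shows that $R_{p'}$ annihilates $u$. The same lemma at $p$ then shows that $u\in\fk_p$, and so $u\in T_zV$ by \eqref{e:tangent}. Thus $e(T_{z'}V,T_zV)\le4J$, and we conclude by Lemma \ref{l:distance}.\end{proof}

The case $J=0$ already solves Bogolyubov's problem for varieties of small codimension.

\begin{cor}\label{c:dense} Let $X$ be a subvariety of codimension $a$ in an algebraic subgroup $L\le G$. Then $XX^{-1}XX^{-1}$ contains a connected algebraic subgroup $H$ of codimension at most $4a$ in $L$.\end{cor}
\begin{proof} Apply Proposition \ref{p:rough} to $Z\coloneqq X*X^{-1}$, with $\fv$ the Lie algebra of $L$ and $J=0$. Here $\delta\ge\dim L-2a$, so every general fibre gives a variety $V\subseteq XX^{-1}$ with $\dim V\ge\dim L-4a$ and $e(V,V)=0$. By Lemma \ref{l:coset}, we may take $H\coloneqq V^{-1}V$.\end{proof}

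\begin{proposition}\label{p:halve} There is an absolute constant $C_1$ such that, whenever $k>0$ and $e(X,X)\le k$, there is a variety $V\subseteq G$ with $e(V,V)\le k/2$ and $d(V,X)\le C_1k$.\end{proposition}
\begin{proof} Take $m$, $Y$, $Z$ and $\fv$ from Proposition \ref{p:invariant} with $\varepsilon\coloneqq1/400$, and put $t\coloneqq C_\varepsilon k$. Proposition \ref{p:rough} applies with $J\coloneqq k/8$ and $\delta\ge m-2t$. It gives $V\subseteq Z$ with $e(V,V)\le k/2$ and
\[\dim V\ge2(m-2t)-(m+t)-k/4\ge\dim X-5t.\]
Let $z\in V$. By \eqref{e:terracini}, there is $y\in Y$ such that $T_zZ$ contains $T_yY$, with codimension $\dim Z-\dim Y\le t$. Hence, for every $x\in X$,
\[e(T_zV,T_xX)\le e(T_zZ,T_yX)+e(T_yX,T_xX)\le t+k.\]
So $e(V,X)\le t+k$, and $d(V,X)=2e(V,X)+\dim X-\dim V\le7t+2k$.\end{proof}

Iterating, we reach Theorem \ref{t:main} in the following form.

\begin{theorem}\label{t:structure} There is an absolute constant $C_0$ such that, whenever $e(X,X)\le k$, there are connected algebraic subgroups $H\le L\le G$ with
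\[d(X,L)\le C_0k,\qquad\dim L-\dim H\le4C_0k\qquad\text{and}\qquad H\subseteq XX^{-1}XX^{-1}.\]
In particular, $\dim H\ge\dim X-5C_0k$ and $\dim HX\le\dim X+C_0k$.\end{theorem}
\begin{proof} Put $C_0\coloneqq2C_1$ and $X_0\coloneqq X$. As long as $e(X_i,X_i)>0$, Proposition \ref{p:halve} provides a variety $X_{i+1}$ with
\[e(X_{i+1},X_{i+1})\le2^{-i-1}k\qquad\text{and}\qquad d(X_{i+1},X_i)\le2^{-i}C_1k.\]
Since $e(X_i,X_i)$ is an integer, it vanishes for some $i$. By Lemma \ref{l:coset}, $X_i$ is then open in a coset $Lg$, with $L$ a connected algebraic subgroup and $g$ rational. Thus $d(X_i,L)=0$, and the triangle inequality gives $d(X,L)\le C_0k$.

A general fibre of $X\to L\backslash G$ has the form $X'x$, where $x\in X$ is rational and $X'\subseteq L$ is a variety of dimension $\dim X-e(X,L)=\dim L-e(L,X)$. Since $X'X'^{-1}\subseteq XX^{-1}$, Corollary \ref{c:dense} applied to $X'$ gives $H$. Finally, $\dim L\ge\dim X-e(X,L)$ and $\dim HX\le\dim LX=\dim X+e(L,X)$.\end{proof}

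For Theorem \ref{t:main}, take $\KK$ algebraically closed and replace $X$ by its smooth locus.

\begin{remark} The theorem also applies, with $2k$ in place of $k$, when $\dim X^2\le\dim X+k$. Indeed, in that case $e(X,X)\le e(X,X^{-1})+e(X^{-1},X)\le2k$.\end{remark}

\begin{remark} The linear dependence on $k$ is optimal. Let $Y$ be a curve in a simple abelian variety of dimension $5$, and let $X$ be the Cartesian product of $k$ copies of $Y$. Then $\dim X=e(X,X)=k$. A connected subgroup of $X-X+X-X$ has dimension at most $4$ in each coordinate, so it is trivial.\end{remark}

\section{Applications to Finite Linear Groups}\label{s:finite}
We now deduce Corollary \ref{c:finite}. Let $\KK$ be an ultraproduct of finite fields whose characteristics tend to infinity. It is a pseudofinite field of characteristic zero, so the preceding sections apply. Write $q$ for its non-standard cardinality, and $u\ll v$ when $u\le Nv$ for some standard $N$. We use three known results.
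\begin{enumerate}
\item[(a)] A non-empty set $D$ of dimension $r$, definable in the ring language, satisfies $q^r\ll|D|\ll q^r$. The constants are uniform in definable families \cite{CDM92}.
\item[(b)] In a sufficiently saturated structure, let $P$ be a definable symmetric subset of a group, such that finitely many left translates of $P$ cover $P^2$. Suppose the definable subsets of $\langle P\rangle$ carry a left invariant finitely additive measure giving $P$ measure $1$. Then $P^4$ contains a subgroup of bounded index in $\langle P\rangle$ which is type-definable in the same language \cite{MW15}.
\item[(c)] In a supersimple theory, such as that of a pseudofinite field, a type-definable subgroup of a definable group is an intersection of definable subgroups \cite[Theorem 5.5.4]{W00}.
\end{enumerate}

\begin{definition} An internal set $D$ of rational points is \emph{large} in a variety $V$ if $|D\cap V|\gg q^{\dim V}$.\end{definition}

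\begin{lmm}\label{l:large} Let $f$ be a morphism on a variety $V$, with chosen open set $U$, and let $D$ be large in $V$. Then $f(D\cap U)$ is large in $f(U)$, and $D$ is large in some general fibre of $f$.\end{lmm}
\begin{proof} By (a), $D$ is large in $U$. Put $r\coloneqq\dim V-\dim f(U)$. By (a) again, the fibres of $f|_U$ have uniformly $\ll q^r$ rational points, which gives the first claim. Also, $f(U)$ has $\ll q^{\dim f(U)}$ rational points, so some fibre contains $\gg q^r$ points of $D$. The same then holds for one of its finitely many components.\end{proof}

\begin{proof}[Proof of Corollary \ref{c:finite}] Put $C\coloneqq5C_0+1$, and suppose that for some $M$ no $c$ works. Choose a counterexample for each $c=1/i$, and form a non-principal ultraproduct. We get a field $\KK$ as above, a definable set $A\subseteq\GL_n(\KK)$, an internal set $B\subseteq A$ with $|B|\gg|A|$, and a non-standard real $K$ with $|B^{-1}B|\le K|B|$. By \L o\'s's theorem, it is enough to find internal $\Gamma$ and $S$ satisfying (1)--(3) for some standard $c>0$.

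Take $G\coloneqq\GL_n$. The irreducible components of the closure of $A$ have dense sets of rational points, so they are defined over $\KK$. By (a), $B$ is large in the smooth locus $X$ of one of them, of dimension $\dim A$. Put $k\coloneqq e(X,X)$. By Lemma \ref{l:large}, $B^{-1}B$ is large in $X^{-1}*X$. Since $|B|\ll q^{\dim X}$, it follows that $q^k\ll K$.

Take $L$ from Theorem \ref{t:structure}. By Lemma \ref{l:large}, $B$ is large in a general fibre $X'x$ of $X\to L\backslash G$, where $x$ is rational and $X'$ has codimension at most $C_0k$ in $L$. Put $E\coloneqq B\cap X'x$, so that $|E|\gg q^{-C_0k}|B|$. If $b,b'\in B$ lie in distinct right cosets of $L(\KK)$, then $E^{-1}b$ and $E^{-1}b'$ are disjoint subsets of $B^{-1}B$. Hence $B$ meets $\ll K^{C_0+1}$ right cosets of $L(\KK)$.

Again by Lemma \ref{l:large}, $EE^{-1}$ is large in $Z\coloneqq X'*X'^{-1}$. So the rational points of $\Lambda(Z)$ lying over $EE^{-1}$ form a set which is large in $\Lambda(Z)$, and therefore in some general fibre of the map $\pi$ used in Corollary \ref{c:dense}. By the proof of that corollary, $BB^{-1}$ is large in a coset $zH$, where $z$ is rational and $H\le L$ is connected of codimension at most $4C_0k$. Put $\Gamma\coloneqq H(\KK)$. By (a), $[L(\KK):\Gamma]\ll K^{4C_0}$ and $|\Gamma|\le|L(\KK)|\ll K^{C_0}|B|$. This proves (1).

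Finally, put $D\coloneqq z^{-1}BB^{-1}\cap\Gamma$ and $P\coloneqq D^{-1}D\subseteq(BB^{-1})^2$. As $|D|\gg|\Gamma|$, a maximal disjoint family of left translates of $D^{-1}$ in $\Gamma$ is finite, so finitely many left translates of $P$ cover $\Gamma$. Pass to a saturated elementary extension in a language which expresses the counting measure, and apply (b) to its reduct to the ring language with a predicate for $B$. We obtain a type-definable subgroup of bounded index in $\Gamma$, contained in $P^4$. By compactness, it lies in a definable symmetric set $S\subseteq\Gamma$ with $S^M\subseteq P^4\subseteq(BB^{-1})^8$, and finitely many translates of $S$ cover $\Gamma$. If $B=A$, the predicate is not needed, and by (c) we may take $S$ to be a subgroup. These properties of $S$ are first order in its parameters, so such a set exists already in $\KK$. This proves (2) and (3).\end{proof}

\end{document}
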